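\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\def\RR{\mathbb{R}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\TT{\mathbb{T}}
\def\OK{\mathcal{O}_K}
\def\cA{\mathcal{A}}
\def\supp{\operatorname{supp}}
\def\tri{\operatorname{tri}}

\begin{document}

\title{Sets of Divergence in $\RR^d$ That Are Not Tube-Null}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $d\ge2$, we construct a H\"older continuous function that vanishes on the unit ball and whose spherical partial Fourier integrals diverge on a subset of that ball which is not tube-null. This gives a negative answer to the question, going back to Carbery, Soria and Vargas, of whether every set of divergence for the localization problem is tube-null. The construction uses the parabola over the ring of integers of a number field of large degree.
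\end{abstract}

\maketitle

\section{Main Results}

Let $d\ge2$. Write $B_r$ for the open ball of radius $r$ about the origin in $\RR^d$, and $e(t)=e^{2\pi it}$. For $f\in L^2(\RR^d)$ and $R>0$, put
$$
S_Rf(x)=\int_{|\xi|<R}\widehat f(\xi)e(x\cdot\xi)\,d\xi .
$$
A set $E\subseteq B_1$ is a \emph{set of divergence} for the localization problem if there is an $f\in L^2(\RR^d)$, vanishing on $B_1$, such that $S_Rf(x)$ diverges as $R\to\infty$ for every $x\in E$.

An \emph{$r$-tube} is the open $r$-neighborhood of a line. A set is \emph{tube-null} if, for every $\varepsilon>0$, it can be covered by countably many tubes whose radii satisfy $\sum_i r_i^{d-1}<\varepsilon$. Every tube-null subset of $B_1$ is a set of divergence \cite{CSV}. We show that the converse is false.

\begin{theorem}\label{main}
For every $d\ge2$, there is a compact set of divergence $E\subseteq B_1$ that is not tube-null. The set $E$ can be taken to have Hausdorff dimension $d-1$, and the function $f$ can be taken to be compactly supported and H\"older continuous.
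\end{theorem}

The dimension cannot be lowered, since sets of dimension less than $d-1$ are tube-null. The smoothness of $f$ is also limited. We show in Proposition \ref{upper} that the converse is \emph{true} for functions in the Sobolev space $H^\sigma$ with $\sigma>\frac{d-1}{2(d+1)}$.

Most of the paper is spent on the following more precise statement.

\begin{theorem}\label{tech}
There is an absolute constant $s\in(0,1)$ with the following property. For every $d\ge2$, there are a compactly supported $f\in C^s(\RR^d)$ that vanishes on $B_1$, and a finite Borel measure $\mu$ with compact support in $B_1$, such that
\begin{enumerate}
\item[(a)] $\mu(T)\lesssim r^{d-1}$ for every $r>0$ and every $r$-tube $T$;
\item[(b)] $\dim_H(\supp\mu)\le d-1$;
\item[(c)] $\limsup_{R\to\infty}R^{-s}|S_Rf(x)|>0$ for all $x$ in a Borel set of positive $\mu$-measure.
\end{enumerate}
\end{theorem}

To deduce Theorem \ref{main}, let $E$ be a compact subset of $\supp\mu$, with $\mu(E)>0$, contained in the set in (c). By (a), every cover of $E$ by tubes satisfies $\sum_i r_i^{d-1}\gtrsim\mu(E)$. Hence $E$ is not tube-null and $\dim_H E\ge d-1$. The reverse inequality is (b).

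\medskip
\noindent\textbf{Notation.}
We write $X\lesssim Y$, or $X=O(Y)$, when $|X|\le CY$ for a constant $C$ that depends only on $d$ and on any parameters shown as subscripts. We write $X\approx Y$ when this holds in both directions. For a continuous compactly supported $h$, we set
$$
\|h\|_X=\sup_{\ell}\Big|\int_\ell h\Big|,
$$
where $\ell$ runs over all lines and the integral is with respect to length. The cardinality of a finite set $A$ is $\#A$.

\section{Background and Motivation}

Riemann's localization principle says that, in one dimension, $S_Rf\to0$ at every point of an open set on which $f$ vanishes. In higher dimensions this is false. Carbery and Soria \cite{CS1} proved that, for $f\in L^2$, it remains true almost everywhere, and in \cite{CS2} they began the study of the exceptional sets.

Carbery, Soria and Vargas \cite{CSV} proved that every tube-null subset of the ball is a set of divergence. The reason is geometric. A wave that starts outside the ball can be aimed along a thin tube, and its cost in $L^2$ is the cross-section of the tube. The natural question is whether this is the only mechanism, that is, whether every set of divergence is tube-null. This question is a main motivation for later work on tube-null sets; see Shmerkin and Suomala \cite{SS} and Py\"or\"al\"a, Shmerkin, Suomala and Wu \cite{PSSW}. As far as we know, it has remained open in every dimension.

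The paper \cite{CSV} also related localization to weighted estimates for the extension operator of the sphere,
$$
\mathcal Eg(x)=\int_{S^{d-1}}g(\omega)e(x\cdot\omega)\,d\omega .
$$
The relevant inequality is
\begin{equation}\label{MT}
\int|\mathcal Eg|^2\,d\nu\lesssim_\varepsilon R^{\alpha+\varepsilon}\,\Big(\sup_{T\text{ a $1$-tube}}\nu(T)\Big)\,\|g\|_{L^2(S^{d-1})}^2 ,
\end{equation}
for $R\ge1$, $\varepsilon>0$, and finite measures $\nu$ carried by $B_R$. Carbery, Iliopoulou and Wang \cite{CIW} proved \eqref{MT} with $\alpha=(d-1)/(d+1)$. (They work with weights. The version for measures follows because $|\mathcal Eg|^2$ is dominated by its convolution with a fixed rapidly decreasing function.)

The Mizohata--Takeuchi conjecture predicted that no factor depending on $R$ is needed in \eqref{MT}. Cairo \cite{Cairo} disproved this by exhibiting a logarithmic loss. Cairo and Zhang \cite{CZ} obtained a power loss for certain perturbed hypersurfaces. Recently, Cairo, Gottlieb Fenves, Kova\v c, Oliveira, Zakharov and Zhang \cite{six} obtained a power loss for a large class of hypersurfaces, including the sphere. Thus \eqref{MT} is known to fail for some $\alpha>0$.

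These results concern an $L^2$ inequality, with a different weight at each scale. Theorem \ref{tech} requires one measure that obeys the tube condition at all scales, and one continuous function that diverges on a fixed portion of that measure.

Our method is modeled on the construction of Salem sets by Fraser and Hambrook \cite{FH}, which extends the one-dimensional construction of Kaufman \cite{Kaufman}. Their key idea is to identify $\ZZ^n$ with the ring of integers of a number field, so that arguments which multiply integers become available in a lattice of any rank. The resulting functions are then multiplied together, at rapidly increasing scales, to produce a measure.

\section{Innovations}

We indicate here which parts of the argument are borrowed and which are new.

\begin{remark}
Fraser and Hambrook use the ring $\OK$ to form quotients $r/q$. We use it to form the parabola $\{(t,t^2):t\in\OK\}$ inside the lattice $\OK^2\cong\ZZ^{2n}$. The degree $n$ is now unrelated to the dimension $d$, and it tends to infinity. One real embedding of $K$ carries the configuration into a plane in $\RR^d$. The fact that nonzero algebraic integers have norm at least one in absolute value keeps its points, and the lines through them, well separated.
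\end{remark}

\begin{remark}
At each real embedding of $K$ we place a Riesz product on generic points of the parabola. This is a form of Cairo's hypercube example \cite{Cairo}, and it gains a large constant. The $n$ gains multiply, while the discriminant costs only a fixed constant to the power $n$. Projections of lattices of high rank were used in this context in \cite{CZ}. The balancing of local gains against a bounded root discriminant is the mechanism in OpenAI's disproof of the unit distance conjecture; see \cite{Alon}. We claim no priority for the resulting power loss in \eqref{MT}, which is the theorem of \cite{six}. We do not use that theorem, because we need the additional structure described next.
\end{remark}

\begin{remark}
The parabola over $\OK$ is a Sidon set in the additive sense. By a classical duality argument (compare \cite{Rudin}), this lets us obtain the gain from a \emph{bounded} function. This is the source of the H\"older continuity in Theorem \ref{tech}.
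\end{remark}

\begin{remark}
The weight that we first construct has very uneven integrals along lines, so it cannot be used as a factor in an infinite product. We average many random translates of it. This makes all line integrals almost constant at a cost smaller than the gain. Random constructions with bounded line integrals appear in \cite{SS}. Because of this step, our example, unlike that of \cite{FH}, is not explicit.
\end{remark}

\section{Upper Bound on the Smoothness}

This section is independent of the rest of the paper.

\begin{prop}\label{upper}
Suppose that \eqref{MT} holds with exponent $\alpha\ge0$. Let $\sigma>\alpha/2$, and let $f\in H^\sigma(\RR^d)$ vanish on $B_1$. Then $S_Rf(x)\to0$ for all $x\in B_1$ outside a tube-null set. In particular, this holds whenever $\sigma>\frac{d-1}{2(d+1)}$.
\end{prop}

\begin{proof}
For $\rho>0$, let $u_\rho(x)=\rho^{d-1}\int_{S^{d-1}}\widehat f(\rho\omega)e(\rho x\cdot\omega)\,d\omega$. Fix $x\in B_1$, and let $\chi$ be a smooth radial function supported in $B_{1-|x|}$ with $\chi(0)=1$. Since $f$ vanishes on $B_1$, the value $S_Rf(x)$ does not change if the kernel of $S_R$ is multiplied by $1-\chi$. The new multiplier $1_{B_R}-1_{B_R}*\widehat\chi$ is radial and is $O_{\chi,k}((1+||\xi|-R|)^{-k})$ for every $k$. By Cauchy--Schwarz,
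$$
|S_Rf(x)|^2\lesssim_\chi\int_0^\infty(1+|\rho-R|)^{-2}|u_\rho(x)|^2\,d\rho .
$$
The integral $\int_0^1|u_\rho(x)|^2d\rho$ is finite. So, by dominated convergence, $S_Rf(x)\to0$ unless $x$ lies in infinitely many of the sets
$$
\Omega_j=\Big\{x\in B_1:\int_{2^j}^{2^{j+1}}|u_\rho(x)|^2\,d\rho>j^{-2}\Big\}.
$$

Put $r=2^{-j}$ and $\varepsilon=(2\sigma-\alpha)/3$. Let $\nu$ be a finite measure on $B_1$ with $\nu(T)\le r^{d-1}$ for all $r$-tubes. Rescaling \eqref{MT} gives, for $2^j\le\rho\le2^{j+1}$,
$$
\int|u_\rho|^2\,d\nu\lesssim_\varepsilon\rho^{\alpha+\varepsilon}\rho^{d-1}\int_{S^{d-1}}|\widehat f(\rho\omega)|^2\,d\omega .
$$
Integrating in $\rho$ and using Chebyshev's inequality, we get $\nu(\Omega_j)\le a_j$, where $a_j=C_{f,\varepsilon}2^{-j\varepsilon}$.

Apply this to a suitable multiple of counting measure on a finite set $P\subseteq\Omega_j$. It shows that some $r$-tube contains at least $(r^{d-1}/a_j)\#P$ points of $P$. Start from a maximal $r$-separated subset of $\Omega_j$, which has $O(r^{-d})$ points, and remove such a tube repeatedly. No point remains after $O(1+ja_jr^{1-d})$ steps. Doubling the radii, we cover $\Omega_j$ by tubes with $\sum_i r_i^{d-1}\lesssim r^{d-1}+ja_j$. This bound is summable in $j$, so $\limsup_j\Omega_j$ is tube-null.
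\end{proof}

\section{Algebraic Number Theory: Lattices and Discriminants}

We use one result about number fields that is not elementary. It is due to Martinet \cite{Martinet}, and rests on the Golod--Shafarevich theorem.

\begin{theorem}\label{fields}
For infinitely many $n$, there is a totally real number field $K$ of degree $n$ whose discriminant satisfies $\Delta_K\le D^n$, where $D=1059$.
\end{theorem}

From now on, $K$ is one of these fields, and ``$n$ large'' refers to this sequence of degrees. Let $\sigma_1,\dots,\sigma_n$ be the embeddings of $K$ into $\RR$. We regard $K$ as a subfield of $\RR$ by means of $\sigma_1$. The map $\boldsymbol\sigma=(\sigma_1,\dots,\sigma_n)$ sends $\OK$ onto a lattice in $\RR^n$ of covolume $\Delta_K^{1/2}$.

\begin{lemma}\label{lattice}
\begin{enumerate}
\item[(i)] A product of $n$ half-open intervals of length $1$ contains at most one point of $\boldsymbol\sigma(\OK)$.
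\item[(ii)] If $x\in\OK$ is nonzero and $|\sigma_ix|\le Y$ for all $i$, then $|x|\ge Y^{1-n}$.
\item[(iii)] Every bounded measurable set $U\subseteq\RR^n$ has a translate that contains at least $|U|D^{-n/2}$ points of $\boldsymbol\sigma(\OK)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For nonzero $x\in\OK$, the product $\prod_i\sigma_ix$ is a nonzero integer. This gives (i) and (ii). For (iii), the number of lattice points in $y+U$ has mean $|U|\Delta_K^{-1/2}$ as $y$ runs over a fundamental domain.
\end{proof}

\section{Algebraic Number Theory: A Positive Definite Function}

Fix $m=2^{25}$. All that we need is the inequality
\begin{equation}\label{mchoice}
m\ge16\cdot12\cdot8^4\sqrt D .
\end{equation}
We first construct the functions to be used at a single real embedding.

\begin{lemma}\label{local}
There are a positive integer $H$, real numbers $y_0,\dots,y_m$ at mutual distance at least $1$, and even positive definite functions $\psi_0,\dots,\psi_m:\RR^2\to[0,1]$ supported in $[-H,H]^2$, such that the following hold for each $j$.
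\begin{enumerate}
\item[(i)] $\psi_j(0,0)=1$.
\item[(ii)] If $|t-(y_k-y_j)|<1$ for some $k$, then $\psi_j(t,t^2)\ge1/8$.
\item[(iii)] For every $\kappa\in\RR$, the set $\{u:\psi_j(u,\kappa u)\ne0\}$ is contained in three open intervals of length $4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $b_0,\dots,b_m\in(0,1)$ algebraically independent over $\QQ$. Fix $j$ and put $a_k=b_k-b_j$. The $a_k$ with $k\neq j$ are algebraically independent. For $\epsilon=(\epsilon_k)_{k\ne j}\in\{-1,0,1\}^m$, let
$$
(p_\epsilon,q_\epsilon)=\sum_{k\ne j}\epsilon_k(a_k,a_k^2).
$$
These points are distinct, and
$$
p_\epsilon q_{\epsilon'}-p_{\epsilon'}q_\epsilon=\sum_{k,l}(\epsilon_k\epsilon'_l-\epsilon'_k\epsilon_l)a_ka_l^2 .
$$
This vanishes only if $\epsilon$ and $\epsilon'$ are linearly dependent. So a line through the origin contains at most three of the points.

It follows that, for a sufficiently large integer $N$ and every $j$, the closed squares of half-side $6/N$ centered at the points $(p_\epsilon,q_\epsilon)$ are disjoint, and each line through the origin meets at most three of them. We also take $N$ so large that the numbers $y_k=Nb_k$ are at mutual distance at least $1$.

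Let $\tri(t)=\max(1-|t|,0)$, and let $|\epsilon|$ be the number of nonzero entries of $\epsilon$. Define
$$
\psi_j(u,v)=\sum_\epsilon2^{-|\epsilon|}\tri\Big(\frac{u-Np_\epsilon}{2}\Big)\tri\Big(\frac{v-N^2q_\epsilon}{6N}\Big).
$$
The Fourier transform of $\psi_j$ is a nonnegative integrable function times
$$
\prod_{k\ne j}\big(1+\cos2\pi(Na_k\xi_1+N^2a_k^2\xi_2)\big),
$$
so $\psi_j$ is positive definite. The map $(u,v)\mapsto(u/N,v/N^2)$ sends the support of each summand into the corresponding square, and it preserves lines through the origin. This gives $0\le\psi_j\le1$, together with (i) and (iii).

If $|t-Na_k|<1$, then $|t^2-N^2a_k^2|\le3N$. The summand centered at $(Na_k,N^2a_k^2)$ is then at least $\frac12\cdot\frac12\cdot\frac12$ at $(t,t^2)$, which gives (ii). Finally, take $H=(m+6)N^2$.
\end{proof}

The number $H$ is an absolute constant. Set
$$
L=(3H)^{2n},\qquad \Pi=\{(t,t^2):t\in\OK\}\subseteq\OK^2 .
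$$
By Lemma \ref{lattice}(ii),
\begin{equation}\label{liouville}
x\in\OK\setminus\{0\}\ \text{ and }\ \max_i|\sigma_ix|\le2H^2\quad\Longrightarrow\quad|x|\ge1/L .
\end{equation}

\begin{prop}\label{global}
There is an even positive definite function $c:\OK^2\to[0,1]$ with $c(0)=1$ whose support $\cA$ has the following properties.
\begin{enumerate}
\item[(i)] If $(u,v)\in\cA$, then $|\sigma_iu|,|\sigma_iv|\le H$ for all $i$. Moreover, $\#\cA\le L$.
\item[(ii)] For every $\kappa\in K$, at most $12^n$ points $(u,v)\in\cA$ satisfy $v=\kappa u$.
\item[(iii)] At least $(m/\sqrt D)^n$ points $\gamma\in\Pi$ satisfy $c(\gamma)\ge8^{-n}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $I_k=[y_k,y_k+1)$ and $I=I_0\cup\dots\cup I_m$. By Lemma \ref{lattice}(iii), there is a $z\in\RR^n$ for which the set
$$
S=\{t\in\OK:\boldsymbol\sigma(t)-z\in I^n\}
$$
has at least $(m/\sqrt D)^n$ elements. Fix $t_*\in S$, and define $j(i)$ by $\sigma_it_*-z_i\in I_{j(i)}$. Put
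$$
c(u,v)=\prod_{i=1}^n\psi_{j(i)}(\sigma_iu,\sigma_iv).
$$
This is a product of positive definite functions on $\OK^2$, so it is positive definite.

By Lemma \ref{lattice}(i), $\#\cA\le(2H+1)^{2n}\le L$, which proves (i). If $(u,\kappa u)\in\cA$, then Lemma \ref{local}(iii), applied with slope $\sigma_i\kappa$, confines each $\sigma_iu$ to $12$ half-open unit intervals. So (ii) also follows from Lemma \ref{lattice}(i). If $t\in S-t_*$, then each $\sigma_it$ is at distance less than $1$ from some $y_k-y_{j(i)}$. Since $\sigma_i(t^2)=(\sigma_it)^2$, Lemma \ref{local}(ii) gives $c(t,t^2)\ge8^{-n}$. This proves (iii).
\end{proof}

\section{Algebraic Number Theory: A Bounded Exponential Sum}

Let $\TT$ be the compact dual group of $\OK^2$, with its Haar probability measure. For $\gamma\in\OK^2$, let $\chi_\gamma$ be the corresponding character of $\TT$. Since $c$ is positive definite,
$$
W=\sum_{\gamma\in\cA}c(\gamma)\chi_\gamma
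$$
satisfies $0\le W\le L$ and $\int_\TT W=1$.

\begin{prop}\label{bounded}
There is a trigonometric polynomial $F=\sum_{\gamma\in\cA}a_\gamma\chi_\gamma$ with $|F|\le1$ on $\TT$ such that
$$
Q:=\sum_{\gamma\in\cA\cap\Pi}a_\gamma c(\gamma)
$$
is real and satisfies $Q\ge2^{-1/2}\,4^n\,12^{n/2}$.
\end{prop}

\begin{proof}
Let $P=\sum_{\gamma\in\cA\cap\Pi}c(\gamma)^2\chi_\gamma$. By Proposition \ref{global}(iii) and \eqref{mchoice},
$$
\|P\|_2^2\ge(m/\sqrt D)^n8^{-4n}\ge16^n12^n .
$$
Since $K$ is a field of characteristic zero, the pair $(t+t',\,t^2+t'^2)$ determines $\{t,t'\}$. Hence $\|P\|_4^4\le2\|P\|_2^4$. H\"older's inequality then gives
$$
\|P\|_1\ge\|P\|_2^3\,\|P\|_4^{-2}\ge2^{-1/2}\|P\|_2 .
$$
Let $P_0=P/|P|$, with $P_0=0$ where $P=0$, and let $F=W*P_0$. Then $|F|\le1$ and $a_\gamma=c(\gamma)\widehat{P_0}(\gamma)$. By Parseval's identity, $Q=\int_\TT P_0\overline P=\|P\|_1$.
\end{proof}

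Note that $|a_\gamma|\le1$ for all $\gamma$.

\section{Proof of Theorem \ref{tech}: The Functions $f_0$ and $w$}

In this section we transfer $F$ and $W$ to $\RR^d$. Fix a smooth $\theta\ge0$ supported in $[-\frac1{100},\frac1{100}]$ with $\int\theta=1$. For $\lambda\ge1$, let $T_\lambda$ be the Fourier multiplier operator with symbol $\theta(|\xi|-\lambda)$. Its kernel is a Schwartz function. Moreover,
\begin{equation}\label{average}
T_\lambda f=-\int\theta'(r)\,S_{\lambda+r}f\,dr,\qquad\text{so}\qquad|T_\lambda f(x)|\lesssim\sup_{|R-\lambda|\le1}|S_Rf(x)| .
\end{equation}

\begin{prop}\label{gadget}
Let $n$ be large and let $\lambda=L^{15}$. There are smooth functions $f_0$ and $w\ge0$ on $\RR^d$, and a number $h$ with $Q\lesssim h\lesssim L$, such that
\begin{enumerate}
\item[(i)] $\supp f_0\subseteq[-\frac2L,\frac2L]^{d-1}\times[10,11]$, and $|\partial^\beta f_0|\lesssim\lambda^{|\beta|}$ for $|\beta|\le2$;
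\item[(ii)] $\supp w\subseteq[-\frac32,\frac32]^d$, $|\nabla w|\lesssim\lambda^3$, and $\|w\|_X\lesssim12^n$;
\item[(iii)] $|T_\lambda f_0|\ge h$ on $\supp w$;
\item[(iv)] $M=\int w$ satisfies $\dfrac{Q}{nh}L^{1-d}\lesssim M\lesssim L^{1-d}$.
\end{enumerate}
\end{prop}

The proof occupies the rest of the section. For $\gamma=(u,v)\in\OK^2$, define
$$
\eta_\gamma=(\sqrt2L^{10}u,\,0,\dots,0,\,-L^5v),\qquad\xi_\gamma=\eta_\gamma+\lambda\mathbf e_d ,
$$
where $\mathbf e_d$ is the last coordinate vector. For each $x\in\RR^d$, the map $\gamma\mapsto e(\eta_\gamma\cdot x)$ is a character of $\OK^2$, that is, a point of $\TT$. Evaluating at this point, and keeping the same letters, we obtain
$$
W(x)=\sum_{\gamma\in\cA}c(\gamma)e(\eta_\gamma\cdot x)\in[0,L],\qquad F(x)=\sum_{\gamma\in\cA}a_\gamma e(\eta_\gamma\cdot x),
$$
with $|F(x)|\le1$. We also set
$$
G(x)=\sum_{\gamma\in\cA\cap\Pi}a_\gamma e(\eta_\gamma\cdot x),\qquad\Theta=[-\tfrac1L,\tfrac1L]^{d-1}\times[-1,1].
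$$

\begin{lemma}\label{lines}
For every line $\ell$, we have $\int_{\ell\cap\Theta}W\lesssim12^n$.
\end{lemma}

\begin{proof}
Let $\omega$ be a unit vector parallel to $\ell$. If $|\omega_d|\le1/2$, then $\ell\cap\Theta$ has length $O(1/L)$, and the integral is $O(1)$.

Suppose $|\omega_d|>1/2$. Then $\eta_\gamma\cdot\omega=-L^5\omega_d(v-\kappa u)$ for a real number $\kappa$ that does not depend on $\gamma$. Call $\gamma\in\cA$ resonant if $|v-\kappa u|<1/(2HL)$. If $(u,v)$ and $(u',v')$ are resonant, then
$$
|uv'-u'v|\le|u||v'-\kappa u'|+|u'||v-\kappa u|<1/L ,
$$
so $uv'=u'v$ by \eqref{liouville}. Similarly, a resonant point with $u=0$ has $v=0$. Thus all resonant points lie on a single line $v=\kappa'u$ with $\kappa'\in K$. By Proposition \ref{global}(ii), they contribute $O(12^n)$.

For any other $\gamma\in\cA$, we have $|\eta_\gamma\cdot\omega|\gtrsim L^4$. So the integral of $e(\eta_\gamma\cdot x)$ over the segment $\ell\cap\Theta$ is $O(L^{-4})$. There are at most $L$ such terms.
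\end{proof}

\begin{lemma}\label{means}
The mean of $W$ over $\Theta$ is $1+O(L^{-3})$, and the mean of $GW$ over $\Theta$ is $Q+O(L^{-2})$.
\end{lemma}

\begin{proof}
Let $\gamma=(u,v)$ be a nonzero element of $\cA+\cA$. By \eqref{liouville}, either $|u|\ge1/L$ or $|v|\ge1/L$. Integrating in $x_1$ or in $x_d$, respectively, shows that $e(\eta_\gamma\cdot x)$ has mean $O(L^{-4})$ over $\Theta$. The expansions of $W$ and $GW$ have at most $L$ and $L^2$ terms, with coefficients of modulus at most $1$. The terms of frequency zero sum to $1$ and to $Q$, since $c$ is even.
\end{proof}

Fix a smooth $\phi:\RR\to[0,1]$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Fix a smooth $\phi_1\ge0$ supported in $[10,11]$ with $\int\phi_1=1$. Define
$$
\Psi(x)=\phi(Lx_1)\cdots\phi(Lx_{d-1})\phi_1(x_d),\qquad f_0(x)=\Psi(x)e(\lambda x_d)F(x).
$$
Part (i) of Proposition \ref{gadget} holds because $|F|\le1$, while $|\partial^\beta F|\lesssim L^{1+10|\beta|}\le\lambda^{|\beta|}$ for $|\beta|\ge1$. Note also that
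\begin{equation}\label{moments}
\int|\zeta|^k|\widehat\Psi(\zeta)|\,d\zeta\lesssim L^k\qquad(k=0,1,2).
\end{equation}

\begin{lemma}\label{filter}
For $n$ large, $|T_\lambda f_0|\ge\frac12|G|-O(L^{-2})$ on $\Theta$.
\end{lemma}

\begin{proof}
We have
$$
T_\lambda f_0(x)=\sum_{\gamma\in\cA}a_\gamma e(\xi_\gamma\cdot x)\int\theta(|\xi_\gamma+\zeta|-\lambda)\widehat\Psi(\zeta)e(\zeta\cdot x)\,d\zeta ,
$$
and the scales were chosen so that
$$
|\xi_\gamma|^2-\lambda^2=2L^{20}(u^2-v)+L^{10}v^2 .
$$

If $\gamma\notin\Pi$, then $|u^2-v|\ge1/L$ by \eqref{liouville}. Hence $||\xi_\gamma|-\lambda|\ge L^4/2$, and the integrand vanishes unless $|\zeta|\ge L^4/4$. By \eqref{moments}, the integral is $O(L^{-3})$.

If $\gamma\in\Pi$, then $|\xi_\gamma|=\lambda+O(L^{-5})$ and $\xi_\gamma/|\xi_\gamma|=\mathbf e_d+O(L^{-5})$. Therefore, for all $\zeta$,
$$
|\xi_\gamma+\zeta|-\lambda=\zeta_d+O\big(L^{-5}+L^{-5}|\zeta|+\lambda^{-1}|\zeta|^2\big).
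$$
By \eqref{moments}, replacing $\theta(|\xi_\gamma+\zeta|-\lambda)$ by $\theta(\zeta_d)$ changes the integral by $O(L^{-4})$. For $x\in\Theta$, the new integral equals
$$
b(x_d)=\iint\theta(r)\phi_1(y)e\big(r(x_d-y)\big)\,dr\,dy .
$$
Here $|r(x_d-y)|\le0.12$, so $\operatorname{Re}b(x_d)\ge1/2$. Summing over $\gamma$ gives
$$
T_\lambda f_0(x)=e(\lambda x_d)b(x_d)G(x)+O(L^{-2})\qquad(x\in\Theta).\qedhere
$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{gadget}]
By Lemmas \ref{means} and \ref{filter}, for $n$ large,
$$
\int_\Theta|T_\lambda f_0|\,W\ge\tfrac14Q|\Theta|,\qquad\int_\Theta W\le2|\Theta| .
$$
The points where $|T_\lambda f_0|<Q/16$ account for at most $Q|\Theta|/8$ of the first integral. Since $\|\widehat{f_0}\|_1\lesssim L$, we have $|T_\lambda f_0|\lesssim L$ and $|\nabla T_\lambda f_0|\lesssim\lambda L$ everywhere. So the remaining values of $|T_\lambda f_0|$ fall into $O(n)$ dyadic ranges. Thus there is an $h$ with $Q/32\le h\lesssim L$ for which the set $Z=\{x\in\Theta:|T_\lambda f_0(x)|\ge2h\}$ satisfies
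$$
\int_ZW\gtrsim\frac{Q|\Theta|}{nh}.
$$
Let $w$ be the convolution of $1_ZW$ with a standard mollifier supported in $B_{\lambda^{-2}}$. Then (iv) holds, and (iii) follows from the gradient bound on $T_\lambda f_0$. Convolution with a probability density does not increase the supremum of the line integrals. So (ii) follows from Lemma \ref{lines} and $W\le L$.
\end{proof}

\section{Proof of Theorem \ref{tech}: Random Translates}

We use Bernstein's inequality in the following form. If $Z_i$ are independent real random variables of mean zero, with $|Z_i|\le a$ and $\sum_i\mathbb EZ_i^2\le b$, then
\begin{equation}\label{bernstein}
\mathbb P\Big(\Big|\sum_iZ_i\Big|>t\Big)\le2\exp\Big(-\frac{t^2}{2b+at}\Big).
\end{equation}

\begin{lemma}\label{flat}
Fix $A,\delta>0$ and a nonnegative $g\in C_c^\infty(B_{1/2})$. Let $w\ge0$ be smooth and supported in $[-\frac32,\frac32]^d$, with
$$
|\nabla w|\le\lambda^A,\qquad M=\int w\ge\lambda^{-A},\qquad\|w\|_X\le Y .
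$$
Put $J=\lceil Y(\log\lambda)^2/M\rceil$. Let $\tau_1,\dots,\tau_J$ be independent and uniformly distributed in $[-2,2]^d$, and let
$$
V(x)=\frac{4^d}{JM}\sum_{i=1}^Jw(x-\tau_i).
$$
Then $\|gV-g\|_X\le\delta$ with probability tending to $1$ as $\lambda\to\infty$, uniformly in $w$ and $Y$.
\end{lemma}

\begin{proof}
For $x\in B_{1/2}$, we have $\mathbb E\,w(x-\tau_i)=4^{-d}M$. So, for a fixed line $\ell$, the integral $\int_\ell gV$ has mean $\int_\ell g\le\|g\|_\infty$. It is a sum of $J$ independent nonnegative terms, each of which is $O_g((\log\lambda)^{-2})$. The sum of their variances is therefore $O_g((\log\lambda)^{-2})$ as well. By \eqref{bernstein},
$$
\mathbb P\Big(\Big|\int_\ell(gV-g)\Big|>\delta/2\Big)\le2\exp\big(-c_{g,\delta}(\log\lambda)^2\big).
$$
For every choice of the $\tau_i$, we have $|\nabla(gV-g)|\lesssim_g\lambda^{2A}$. Hence there is a fixed family of $O_{g,\delta}(\lambda^{O_A(1)})$ lines such that the integral of $gV-g$ over any line meeting $B_{1/2}$ is within $\delta/2$ of its integral over a member of the family. A union bound finishes the proof.
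\end{proof}

\section{Proof of Theorem \ref{tech}: Recursive Estimate}

Define
$$
s=\frac{\log(3/2)}{30\log(3H)},\qquad\Omega=[-3,3]^{d-1}\times[8,13].
$$
Then $s$ is an absolute constant, $\Omega$ is disjoint from $B_1$, and $\lambda^s=(3/2)^n$ when $\lambda=L^{15}$.

\begin{prop}\label{step}
Let $\delta>0$, $\lambda_0\ge1$, and let $g\in C_c^\infty(B_{1/2})$ be nonnegative. There are $\lambda\ge\lambda_0$, $r\in(0,\delta)$, a nonnegative smooth $g^*$ with $\supp g^*\subseteq\supp g$, and a smooth $f^*$ supported in $\Omega$, such that
\begin{enumerate}
\item[(i)] $\|g^*-g\|_X\le\delta$;
\item[(ii)] $\supp g^*$ is covered by $O(r^{1-d}(\log r)^2)$ balls of radius $r$;
\item[(iii)] $\|f^*\|_{C^s}\le\delta$;
\item[(iv)] $\displaystyle\int_{\{|T_\lambda f^*|\ge3\lambda^s\}}g^*\ge\frac14\int g^*$.
\end{enumerate}
\end{prop}

\begin{proof}
We first thin out the support. Let $w_0\ge0$ be a fixed nonzero smooth function supported in $B_1$. The function $r^{-1}w_0(x/r)$ has integral $\approx r^{d-1}$ and line integrals $O(1)$. Apply Lemma \ref{flat} to it, with $1/r$ in place of $\lambda$ and with $r$ small. This gives a nonnegative smooth $g'$ with $\supp g'\subseteq\supp g$ and $\|g'-g\|_X\le\delta/2$, whose support is covered as in (ii).

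Now let $n$ be large, and take $\lambda,f_0,w,h,M$ from Proposition \ref{gadget}. Note that $\log\lambda\approx n$ and $M\ge\lambda^{-d}$. Apply Lemma \ref{flat} to $g'$ and $w$, with $Y\approx12^n$, so that $J\approx12^nn^2/M$. Let $\epsilon_1,\dots,\epsilon_J$ be independent random signs, independent of the $\tau_i$. Define
$$
g^*=g'V,\qquad f_1(x)=\sum_{i=1}^J\epsilon_if_0(x-\tau_i),\qquad f^*=\frac{3\lambda^s}{h}f_1 .
$$
The support conditions and (ii) always hold. By Lemma \ref{flat}, (i) holds with probability $1-o(1)$ as $n\to\infty$.

Next we consider (iii). Put $b=JL^{1-d}$. By Proposition \ref{gadget}(iv),
\begin{equation}\label{bbounds}
n^2\lesssim b\lesssim12^nn^3h/Q .
\end{equation}
For fixed $x$, the summands of $f_1(x)$ are independent, have mean zero, and are $O(1)$. Each is nonzero with probability $O(L^{1-d})$. The same is true of the summands of $\lambda^{-1}\partial_jf_1(x)$. Apply \eqref{bernstein} to real and imaginary parts, with $t=n\sqrt b$. By the lower bound in \eqref{bbounds},
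\begin{equation}\label{sup}
|f_1(x)|+\lambda^{-1}|\nabla f_1(x)|\lesssim n\sqrt b
\end{equation}
except with probability $O(e^{-cn^2})$. The first and second derivatives of $f_1$ are always at most $e^{O(n)}$. A union bound over a net of $e^{O(n)}$ points of $\Omega$ therefore shows that, with probability $1-o(1)$, \eqref{sup} holds for all $x$.

In that event $\|f_1\|_{C^s}\lesssim\lambda^sn\sqrt b$. Using \eqref{bbounds}, $h\gtrsim Q$, and Proposition \ref{bounded}, we obtain
$$
\|f^*\|_{C^s}\lesssim\lambda^{2s}n^{5/2}\Big(\frac{12^n}{hQ}\Big)^{1/2}\lesssim\lambda^{2s}n^{5/2}\,\frac{12^{n/2}}{Q}\lesssim n^{5/2}\Big(\frac9{16}\Big)^n .
$$
So (iii) holds with probability $1-o(1)$.

Finally, fix the $\tau_i$, and suppose $g^*(x)>0$. Then $x-\tau_i\in\supp w$ for some $i$, and so $|T_\lambda f_0(x-\tau_i)|\ge h$. Reversing the sign $\epsilon_i$ changes $T_\lambda f_1(x)$ by at least $2h$. Hence $|T_\lambda f_1(x)|\ge h$ for at least half of all choices of signs. The proportion of the mass of $g^*$ that lies in $\{|T_\lambda f^*|\ge3\lambda^s\}$ thus has expectation at least $1/2$. As this proportion is at most $1$, it is at least $1/4$ with probability at least $1/3$. (If $g^*=0$, then (iv) is trivial.)

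For $n$ large, (i)--(iv) therefore hold together with positive probability.
\end{proof}

\section{Proof of Theorem \ref{tech}: The Measure $\mu$ and the Function $f$}

Let $g_0\in C_c^\infty(B_{1/2})$ be nonnegative with integral $1$. For $k=1,2,\dots$, we apply Proposition \ref{step} to $g_{k-1}$, with a parameter $\delta_k$ chosen below, and call the output $\lambda_k,r_k,g_k,f_k$. We then put
$$
U_k=\{x\in B_1:|T_{\lambda_k}f_k(x)|>2\lambda_k^s\}.
$$
We also choose $\chi_k\in C_c^\infty(U_k)$, with values in $[0,1]$, that equals $1$ on the compact set $\{x\in\overline{B_{1/2}}:|T_{\lambda_k}f_k(x)|\ge3\lambda_k^s\}$.

The parameters at step $k$ are chosen as follows. Take $\delta_k\le2^{-k}/100$ so small that, for all $j<k$,
\begin{equation}\label{deltas}
\delta_k\|\widehat{\chi_j}\|_1\le2^{-k}/100,\qquad\delta_k\|T_{\lambda_j}\|_{L^\infty\to L^\infty}\le2^{-k}.
\end{equation}
Require $\lambda_k\ge k$ to be so large that
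\begin{equation}\label{lambdas}
\|T_{\lambda_k}(f_1+\dots+f_{k-1})\|_\infty\le1 .
\end{equation}
This is possible because $f_1+\dots+f_{k-1}$ is a Schwartz function.

\medskip
\noindent\textbf{The measure.}
Given $\xi\in\RR^d$, choose a direction orthogonal to $\xi$, and compute $\widehat{g_k}(\xi)-\widehat{g_{k-1}}(\xi)$ by integrating first along lines in that direction. The projection of $B_{1/2}$ has $(d-1)$-dimensional volume at most $1$. So
\begin{equation}\label{cauchy}
\|\widehat{g_k}-\widehat{g_{k-1}}\|_\infty\le\|g_k-g_{k-1}\|_X\le\delta_k .
\end{equation}
Thus $\widehat{g_k}$ converges uniformly, and $0.99\le\int g_k\le1.01$ for all $k$. By L\'evy's continuity theorem, the measures $g_k\,dx$ converge weakly to a finite measure $\mu$. The supports of the $g_k$ are nested, so each of them contains $\supp\mu$.

We have $\|g_k\|_X\le\|g_0\|_X+1$. Hence $\int_Tg_k\lesssim r^{d-1}$ for every $r$-tube $T$, uniformly in $k$. Tubes are open, so the same bound holds for $\mu(T)$. This proves (a). Since $r_k\to0$, part (b) follows from Proposition \ref{step}(ii).

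By \eqref{deltas}, \eqref{cauchy}, and Parseval's identity,
$$
\Big|\int\chi_k\,d\mu-\int\chi_kg_k\Big|\le\|\widehat{\chi_k}\|_1\sum_{l>k}\delta_l\le\frac1{100}.
$$
Together with Proposition \ref{step}(iv), this gives $\mu(U_k)\ge0.99/4-0.01>1/5$. Since $\mu$ is finite, the Borel set $U=\limsup_kU_k$ satisfies $\mu(U)\ge1/5$.

\medskip
\noindent\textbf{The function.}
Let $f=\sum_kf_k$. The series converges in $C^s$, and $f$ is supported in $\Omega$. In particular, $f$ vanishes on $B_1$. By \eqref{deltas} and \eqref{lambdas}, $\|T_{\lambda_k}(f-f_k)\|_\infty\le2$. So, by \eqref{average}, for $k$ large and $x\in U_k$,
$$
\sup_{|R-\lambda_k|\le1}|S_Rf(x)|\gtrsim|T_{\lambda_k}f(x)|\ge2\lambda_k^s-2\ge\lambda_k^s .
$$
Each point of $U$ lies in $U_k$ for infinitely many $k$. This proves (c), and with it Theorems \ref{tech} and \ref{main}. \qed

\begin{thebibliography}{99}

\bibitem{Alon} N. Alon, T. F. Bloom, W. T. Gowers, D. Litt, W. Sawin, A. Shankar, J. Tsimerman, V. Wang and M. M. Wood, \emph{Remarks on the disproof of the unit distance conjecture}, arXiv:2605.20695.

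\bibitem{Cairo} H. Cairo, \emph{A counterexample to the Mizohata--Takeuchi conjecture}, arXiv:2502.06137.

\bibitem{six} H. Cairo, I. Gottlieb Fenves, V. Kova\v c, I. Oliveira, D. Zakharov and R. Zhang, \emph{Power loss for the local Mizohata--Takeuchi estimate on smooth hypersurfaces}, arXiv:2611.22465.

\bibitem{CZ} H. Cairo and R. Zhang, \emph{Power loss for the Mizohata--Takeuchi conjecture on $C^k$ convex hypersurfaces}, arXiv:2512.08064.

\bibitem{CIW} A. Carbery, M. Iliopoulou and H. Wang, \emph{Some sharp inequalities of Mizohata--Takeuchi-type}, Rev. Mat. Iberoam. 40 (2024), 1387--1418.

\bibitem{CS1} A. Carbery and F. Soria, \emph{Almost-everywhere convergence of Fourier integrals for functions in Sobolev spaces, and an $L^2$-localisation principle}, Rev. Mat. Iberoam. 4 (1988).

\bibitem{CS2} A. Carbery and F. Soria, \emph{Sets of divergence for the localization problem for Fourier integrals}, C. R. Acad. Sci. Paris 325 (1997).

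\bibitem{CSV} A. Carbery, F. Soria and A. Vargas, \emph{Localisation and weighted inequalities for spherical Fourier means}, J. Anal. Math. 103 (2007).

\bibitem{FH} R. Fraser and K. Hambrook, \emph{Explicit Salem sets in $\RR^n$}, Adv. Math. 416 (2023).

\bibitem{Kaufman} R. Kaufman, \emph{On the theorem of Jarn\'{\i}k and Besicovitch}, Acta Arith. 39 (1981).

\bibitem{Martinet} J. Martinet, \emph{Tours de corps de classes et estimations de discriminants}, Invent. Math. 44 (1978).

\bibitem{PSSW} A. Py\"or\"al\"a, P. Shmerkin, V. Suomala and M. Wu, \emph{Covering the Sierpi\'nski carpet with tubes}, arXiv preprint (2020).

\bibitem{Rudin} W. Rudin, \emph{Trigonometric series with gaps}, J. Math. Mech. 9 (1960).

\bibitem{SS} P. Shmerkin and V. Suomala, \emph{Sets which are not tube null and intersections of random measures}, J. London Math. Soc. 91 (2015).

\end{thebibliography}

\end{document}
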